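\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SN}{\mathbb{S}^{N}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\TV}{d_{\rm TV}}
\newcommand{\Eu}{\mathsf{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sol}{\mathcal{Z}}

\begin{document}
\title[Sampling up to the shattering threshold]{Sampling for large random polynomial systems up to the shattering threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For systems of $K\le\alpha N$ random polynomial equations on the unit sphere of $\R^{N+1}$, we give a polynomial time algorithm which samples from the Gibbs measure of the least squares energy, with vanishing error in total variation, everywhere below the dynamical (shattering) threshold. This region contains the square systems of Kostlan at every positive temperature. As a special case, spherical mixed $p$-spin glasses can be sampled up to the shattering temperature, the conjectured limit of efficient sampling. For Kostlan--Shub--Smale systems of bounded degree with $K\le N-N^{2/3+\epsilon}$, the algorithm also samples uniformly from the exact zero set.
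\end{abstract}

\maketitle

\section{Introduction}

The random systems of Kostlan \cite{Kostlan} and Shub and Smale \cite{ShubSmale} typically have many real solutions. Subag \cite{Subag} proved that for $K\le N$ equations on the sphere $\SN\subset\R^{N+1}$, the size of the zero set concentrates around its mean as $N\to\infty$. Montanari and Subag \cite{MS1,MS2} then gave algorithms which find \emph{some} solution, or near-solution, in large ranges of parameters. This paper asks whether one can find a \emph{typical} one. Over the complex numbers, the algorithm of Beltr\'an and Pardo \cite{BP} for Smale's 17th problem returns a uniformly distributed root. Over the reals, the question includes the problem of sampling spherical spin glasses. There the conjectured answer is that efficient sampling is possible up to the shattering transition, but the algorithms we know of stop strictly before it. We prove that this transition can be reached, for spin glasses and for polynomial systems alike.

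Fix $d\ge2$ and real $\gamma_2,\dots,\gamma_d$ with $\sum\gamma_p^2=1$. For independent tensors $\mathbf G_p\in(\R^{N+1})^{\otimes p}$ with i.i.d.\ standard Gaussian entries, set
\begin{equation}\label{eq:f}
f(x)=\sum_{p=2}^d\gamma_p\langle\mathbf G_p,x^{\otimes p}\rangle,\qquad \E f(x)f(y)=\xi(x\cdot y),\qquad \xi(q)=\sum_{p=2}^d\gamma_p^2q^p.
\end{equation}
Let $F=(f^{(1)},\dots,f^{(K)})$ consist of independent copies of $f$, and write $dx$ for the uniform probability measure on $\SN$. Given $a\ge0$ and $b\in\R$, the \emph{Gibbs measure} is the probability measure
\[
\pi_K(dx)\propto e^{H_K(x)}dx,\qquad H_K(x)=\sum_{k=1}^KU(f^{(k)}(x)),\qquad U(s)=bs-\frac a2s^2.
\]
With $a=\tau^{-2}$ and $b=z\tau^{-2}$, its density is proportional to $\exp(-\sum_k(f^{(k)}(x)-z)^2/2\tau^2)$. It then describes a random solution of the equations $f^{(k)}(x)=z$ at tolerance $\tau$. With $a=0$ it is the Gibbs measure of a spin glass.

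Put $\theta=a/(1+a)$ and $\mu=b/(1+a)$. We say that $\alpha>0$ is \emph{below the shattering threshold} if
\begin{equation}\label{eq:NS}
\sup_{0<q<1}\ \alpha\,\frac{1-q}{q}\,\xi'(q)\Big(\mu^2+\frac{\theta^2\xi(q)}{1-\theta\xi(q)}\Big)<1.
\end{equation}
This is the condition that rules out a plateau in the mean-field equations of the equilibrium dynamics, which we derive in Section \ref{sec:limit}.

Our algorithms take the coefficients of the system as input. They work with real numbers, and an arithmetic operation, comparison, square root, exponential, or draw of a Gaussian or uniform variable costs one unit of time.

\begin{thm}[Sampling]\label{thm:main}
Assume \eqref{eq:NS}. There is a randomized polynomial time algorithm, using $O(N^{12})$ evaluations of the system, whose output $x^{\rm alg}$ satisfies
\[
\lim_{N\to\infty}\ \sup_{K\le\alpha N}\E\,\TV\big({\rm Law}(x^{\rm alg}\,|\,F),\,\pi_K\big)=0.
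\]
\end{thm}

For the equations $F(x)=0$ we have $\mu=0$. Convexity gives $(1-q)\xi'(q)\le1-\xi(q)$ and $\xi(q)\le q$, so the left-hand side of \eqref{eq:NS} is at most $\alpha\theta^2$. The theorem therefore covers all $K\le N$, including square systems, for every $\xi$ and every fixed $\tau>0$. The case $a=0$ gives the following.

\begin{cor}[Spin glasses]\label{cor:spin}
Suppose that $\beta^2\xi''(0)<1$ and
\begin{equation}\label{eq:sh}
\beta^2\xi'(q)<\frac{q}{1-q}\qquad\text{for all }q\in(0,1).
\end{equation}
Then the measure on $\SN$ with density proportional to $\exp(\beta\sqrt{N+1}\,f(x))$ can be sampled in polynomial time, with expected total variation error tending to zero.
\end{cor}

For homogeneous systems we can also remove the tolerance.

\begin{thm}[Exact zeros]\label{thm:zeros}
Fix $d\ge2$ and $\epsilon,A>0$. Let $K\le N-N^{2/3+\epsilon}$, and let the $f^{(k)}$ be independent with covariances $(x\cdot y)^{d_k}$, where $2\le d_k\le d$. Let $\sigma_V$ be the normalized Hausdorff measure on $V=\{x\in\SN:F(x)=0\}$. There is a randomized polynomial time algorithm whose output lies, with probability $1-o(1)$, within distance $N^{-A}$ of a random point $x^*$ such that
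\[
\E\,\TV\big({\rm Law}(x^*\,|\,F),\,\sigma_V\big)=o(1).
\]
Both errors are uniform in $K$ and the degrees.
\end{thm}

The main step towards Theorem \ref{thm:main} is an estimate for Langevin dynamics. Let $w(s)=e^{U(s)}/\E e^{U(g)}$, with $g$ a standard Gaussian variable. The \emph{planted law} of the pair $(F,x)$ is
\[
\P_K^*(dF,dx)=\prod_{k=1}^Kw(f^{(k)}(x))\,\P(dF)\,dx.
\]
Under this law, $x$ has distribution $\pi_K$ given $F$. Draw $(F,x_0)$ from $\P^*_K$, and let $(x_t)$ be the diffusion on $\SN$ with generator
\[
L=\frac1N\big(\Delta+\nabla H_K\cdot\nabla\big),
\]
which is reversible for $\pi_K$. Set $O_{N,K}(t)=\E^*_K(x_0\cdot x_t)^2$, and let $\bar O_{N,\lambda}(t)$ be its average over a Poisson number $K$ of mean $\lambda N$.

\begin{thm}[Decorrelation]\label{thm:decor}
Assume \eqref{eq:NS}. There is a constant $C$ such that $\bar O_{N,\lambda}(t)\le C/N$ for all $N$, all $\lambda\le\alpha$ and all $t\ge(\log N)^2$.
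\end{thm}

The order $1/N$ is optimal, being that of two independent uniform points.

Condition \eqref{eq:sh} defines the dynamical transition of Crisanti, Horner and Sommers \cite{CHS}. Gheissari and Jagannath \cite{GJ} proved rapid mixing of Langevin dynamics for small $\beta$. Building on the stochastic localization algorithm of El Alaoui, Montanari and Sellke \cite{AMS1}, Huang, Montanari and Pham \cite{HMP} obtained a sampler in total variation when $\beta^2\xi''(q)<(1-q)^{-2}$ on $[0,1)$. Huang, Mohanty, Rajaraman and Wu \cite{HMRW} showed that simulated annealing succeeds under the same condition. These are the best earlier results known to us. Their condition implies \eqref{eq:sh} by integration, and it is strictly stronger. For $\xi(q)=q^p$ and $p\to\infty$ it allows $\beta<e/2$, whereas \eqref{eq:sh} allows $\beta<\sqrt e$. The gap is believed to be inherent to stochastic localization \cite{GDKZ,HMP}. In the other direction, shattering and the failure of stable sampling algorithms were proved in \cite{AMS2} for pure models with large $p$, in a range of $\beta$ starting at a large absolute constant. For systems with a right-hand side, the physics literature has studied the phase diagram, dynamics and topology \cite{Urbani,KU,KD}, and \cite{MS3} proves a lower bound for Lipschitz search algorithms.

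We do not prove that sampling is hard when \eqref{eq:NS} fails, nor that Langevin dynamics mixes from a uniform starting point. Theorem \ref{thm:zeros} does not reach the exact roots of square systems.

The proof has two parts. The first reduces sampling to decorrelation. We add the equations one at a time and keep importance weights. A new equation is independent of everything the algorithm has done so far, so the weights form a martingale. Their conditional variances depend only on the overlap between two runs of a Markov chain, and no mixing estimate is needed. Growth with weights goes back to Rosenbluth and Rosenbluth \cite{RR}, the addition of random constraints one by one appears in \cite{KK,Efthymiou}, and the role of entropy in importance sampling is explained in \cite{CD}.

The second part is Theorem \ref{thm:decor}. Mean-field equations of the kind proved in \cite{BDG,DS} describe the dynamics at bounded times. The errors in their derivation grow exponentially with time, which is too fast for our purpose. We observe that the spectral moments of $L$ under the planted law are polynomials in $1/N$. This lets us use the polynomial method that Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} developed for strong convergence of random matrices, and it gives errors that grow only polynomially with time.

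Section \ref{sec:limit} treats the limit $N\to\infty$ at fixed time, and Section \ref{sec:poly} deduces Theorem \ref{thm:decor}. The algorithm is described and analyzed in Section \ref{sec:alg}, and applied to exact zeros in Section \ref{sec:zeros}. Throughout, $c$ and $C$ are positive constants which may depend on the fixed parameters, but not on $N$, $K$, $\lambda$ or $t$.

\section{\label{sec:limit}Dynamics on bounded time intervals}

In this section and the next, expectations are under the planted law and we write $H=H_K$. Given $x_0$, the polynomials $f^{(k)}$ are independent and Gaussian. They can be realized as
\begin{equation}\label{eq:planted}
f^{(k)}(y)=\tilde f^{(k)}(y)+\big(\mu-(1-\sqrt{1-\theta})\tilde f^{(k)}(x_0)\big)\xi(x_0\cdot y),
\end{equation}
where $\tilde F$ has law $\P$. Indeed, the weight $w$ only changes the law of $f^{(k)}(x_0)$, to $\mathsf N(\mu,1-\theta)$. On the level of the Gaussian tensors, \eqref{eq:planted} is an affine contraction.

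Let $F_p$ be the homogeneous part of $F$ of degree $p$, and set
\[
\Lambda=1+\frac KN+\frac1N\sum_p\sup_{\SN}|F_p|^2.
\]
The usual net bound for the injective norm of a Gaussian tensor gives $\sup|\tilde F_p|\le C\sqrt{N+K}+s$ with probability at least $1-e^{-cs^2}$. Hence, by \eqref{eq:planted},
\begin{equation}\label{eq:Lambda}
\E e^{cN\Lambda}\le e^{CN},
\end{equation}
both for fixed $K\le(\alpha+1)N$ and for Poisson $K$ of mean at most $\alpha N$. In particular, $\E\Lambda^j\le C^j$ for $j\le N$, $\E e^{s\Lambda}\le e^{Cs}$ for $0\le s\le cN$, and $\Lambda\le C$ with probability at least $1-e^{-N}$.

For a polynomial $u$ on $\R^{N+1}$ with homogeneous parts $u_i$, and for $\varrho\ge1$, define $\|u\|_\varrho=\sum_i\varrho^i\sup_{\SN}|u_i|$. Write $\nabla_0$ and $\Delta_0$ for the Euclidean gradient and Laplacian, and let $\Eu=x\cdot\nabla_0$. On the sphere,
\begin{equation}\label{eq:ambient}
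NLu=\Delta_0u-\Eu^2u-(N-1)\Eu u+\nabla_0H\cdot\nabla_0u-(\Eu H)(\Eu u).
\end{equation}
We use this formula to define $Lu$ as a polynomial, of degree at most $\deg u+2d$. By Banach's theorem \cite{Banach}, a symmetric multilinear form on a Euclidean space attains its norm on the diagonal. So on $\SN$ we have $|\nabla_0u_i|\le i\sup|u_i|$ and $\|\nabla_0^2u_i\|_{\rm op}\le i^2\sup|u_i|$. Since $\|H\|_1\le CN\Lambda$, it follows that
\begin{equation}\label{eq:Lbound}
\|Lu\|_\varrho\le C\Big(\frac{n^2}{\varrho^2}+\frac{n^2}N+n\varrho^{2d}\Lambda\Big)\|u\|_\varrho\qquad\text{if }\deg u\le n.
\end{equation}

Let $h_k=U'(f^{(k)})=b-af^{(k)}$ and $h=(h_k)_{k\le K}$. Let $D(x)=-x+\nabla H(x)/N$ be the result of applying $L$ to the coordinate functions. By the bounds above, uniformly on $\SN$,
\begin{equation}\label{eq:bounds}
|h|^2+\|\nabla h\|_{\rm op}^2+|\nabla H|+\|\nabla^2H\|_{\rm op}\le CN\Lambda,\qquad|Lh|^2\le CN\Lambda^3,\qquad|D|\le C\Lambda.
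\end{equation}

For the rest of the section, $K=K_N$ is deterministic and $K/N\to\lambda\in[0,\alpha]$.

\begin{lem}\label{lem:conc}
For fixed $s$ and $t$, the variances of $x_s\cdot x_t$ and of $h(x_s)\cdot h(x_t)/N$ tend to zero.
\end{lem}

\begin{proof}
By stationarity and rotational invariance, we may take $s=0$ and fix $x_0$. Let $g(y)$ be either $x_0\cdot y$ or $h(x_0)\cdot h(y)/N$, and let $P_t=e^{tL}$. The sphere has non-negative Ricci curvature and $\|\nabla^2H\|_{\rm op}\le CN\Lambda$. The Bakry--\'Emery gradient bound \cite{BGL} thus gives $\|\nabla P_tg\|_\infty\le C\Lambda e^{C\Lambda t}$. Therefore
\[
{\rm Var}(g(x_t)\,|\,F)=\frac2N\int_0^tP_s\big(|\nabla P_{t-s}g|^2\big)(x_0)\,ds\le\frac{e^{C(1+t)\Lambda}}N.
\]
It remains to treat the conditional mean $P_tg(x_0)$. Move the Gaussian tensors of $\tilde F$ at unit speed. Then $F$ changes at a rate $\dot F$ whose homogeneous parts are bounded by $1$ on $\SN$. Consequently $\dot H=h\cdot\dot F$ satisfies $|\nabla\dot H|\le C\sqrt{N\Lambda}$, and $|\dot g|\le C\sqrt{\Lambda/N}$. By Duhamel's formula, the derivative of $P_tg$ is
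\[
P_t\dot g+\frac1N\int_0^tP_s\big(\nabla\dot H\cdot\nabla P_{t-s}g\big)\,ds,
\]
which is bounded by $e^{C(1+t)\Lambda}/\sqrt N$. The Gaussian Poincar\'e inequality and \eqref{eq:Lambda} complete the proof.
\end{proof}

Define $q_N(t)=\E\,x_0\cdot x_t$ and $r_N(t)=\E\,h(x_0)\cdot h(x_t)/N$. By reversibility and the spectral theorem, these functions are non-negative, non-increasing and convex, and
\begin{equation}\label{eq:means}
\E\,x_t\cdot D(x_s)=q_N'(|t-s|),\qquad\frac1N\E\,h(x_t)\cdot Lh(x_s)=r_N'(|t-s|).
\end{equation}
Their second derivatives are at most $\E|D(x_0)|^2$ and $\E|Lh(x_0)|^2/N$, hence at most a constant $C_0$. So every subsequence has a further subsequence along which $(q_N,r_N)$ converges in $C^1$ on bounded intervals.

\begin{lem}\label{lem:MCT}
Any such limit $(q,r)$ satisfies, for all $t\ge0$,
\begin{align}
q'(t)+q(t)&=-\int_0^tr(t-s)\,\xi'(q(t-s))\,q'(s)\,ds,\label{eq:q}\\
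r(t)&=\lambda\mu^2+\lambda a\theta\,\xi(q(t))+\theta\int_0^t\xi(q(t-s))\,r'(s)\,ds.\label{eq:r}
\end{align}
\end{lem}

\begin{proof}
Take as reference measure the product of $\P$ and the law of the stationary diffusion with generator $\Delta/N$. By Girsanov's and It\^o's formulas, the law of $(F,(x_s)_{s\le t})$ has density proportional to
\[
\exp\Big(\frac{H(x_0)+H(x_t)}2-\int_0^t\Big(\frac{\Delta H}{2N}+\frac{|\nabla H|^2}{4N}\Big)(x_s)\,ds\Big).
\]
The derivative of the exponent with respect to $H$, in the direction of a function $\psi$, is
\[
\mathcal I(\psi)=\frac12\Big(\psi(x_0)+\psi(x_t)-\int_0^tL\psi(x_s)\,ds\Big).
\]
Let $\ell$ be a linear functional on polynomials, which may depend on the path. For a fixed path, let $\kappa(y)$ be the covariance of $\ell(f)$ and $f(y)$ under $\P$. Gaussian integration by parts in $f^{(k)}$, with the path held fixed, gives for $\sigma\in\{0,t\}$
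\begin{equation}\label{eq:IBP}
\E\big[\ell(f^{(k)})h_k(x_\sigma)\big]=-a\,\E\kappa(x_\sigma)+\E\big[h_k(x_\sigma)\,\mathcal I(h_k\kappa)\big].
\end{equation}
For the two functionals used below, all terms are integrable by \eqref{eq:Lambda}, which justifies this step.

In both cases $\kappa(y)=\Theta(x_0\cdot y,x_t\cdot y)$, where $\Theta$ is a polynomial whose coefficients depend polynomially on $x_0\cdot x_t$. By the product and chain rules and \eqref{eq:bounds},
\[
\frac1N\sum_kh_k(x_\sigma)L(h_k\kappa)(x_s)=\frac{h(x_\sigma)\cdot h(x_s)}N\big(\partial_1\Theta\,x_0+\partial_2\Theta\,x_t\big)\cdot D(x_s)+\Theta\,\frac{h(x_\sigma)\cdot Lh(x_s)}N+O\Big(\frac\Lambda N\Big),
\]
with $\Theta$ evaluated at $(x_0\cdot x_s,x_t\cdot x_s)$. Each term on the right is a product of variables covered by Lemma \ref{lem:conc} and a single variable whose mean is given by \eqref{eq:means}. All of them are bounded by powers of $C\Lambda$, so the expectations factorize in the limit.

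To record the result, write the limit of $\kappa(x_s)\,h(x_\sigma)\cdot h(x_s)/N$ as $J(s,t-s)$. Here the correlations of $x_s$ with $x_0$ depend on the first argument of $J$, and those with $x_t$ on the second. The expectation of the last display then tends to $(\partial_1+\partial_2)J(s,t-s)$. Since $(\partial_1-\partial_2)J(s,t-s)$ is a total derivative in $s$,
\begin{equation}\label{eq:J}
\frac1N\sum_k\E\big[h_k(x_\sigma)\,\mathcal I(h_k\kappa)\big]\longrightarrow J(t,0)-\int_0^t\partial_1J(s,t-s)\,ds.
\end{equation}

First take $\ell(f)=x_0\cdot\nabla f(x_t)$ and $\sigma=t$. Then
\[
\kappa(y)=\xi'(x_t\cdot y)\big(x_0\cdot y-(x_0\cdot x_t)(x_t\cdot y)\big),\qquad J(u,v)=r(v)\xi'(q(v))\big(q(u)-q(t)q(v)\big).
\]
Both $\kappa(x_t)$ and $J(t,0)$ vanish. Summing the left-hand side of \eqref{eq:IBP} over $k$ and dividing by $N$ gives $\E\,x_0\cdot\nabla H(x_t)/N=q_N'(t)+q_N(t)$. This proves \eqref{eq:q}.

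Next take $\ell(f)=f(x_t)$ and $\sigma=0$, so that $\kappa(y)=\xi(x_t\cdot y)$ and $J(u,v)=r(u)\xi(q(v))$. By \eqref{eq:IBP} and \eqref{eq:J},
\[
\frac1N\E\,F(x_t)\cdot h(x_0)\longrightarrow-\lambda a\,\xi(q(t))+r(t)-\int_0^tr'(s)\xi(q(t-s))\,ds.
\]
Since $h_k=b-af^{(k)}$ and $\E h_k(x_0)=\mu$, the number $r(t)$ equals $\lambda b\mu$ minus $a$ times this limit. Rearranging gives \eqref{eq:r}.
\end{proof}

The next lemma is the only place where \eqref{eq:NS} is used. It is proved in the appendix. For equations with a single correlation function, see also \cite{GS,DGM}.

\begin{lem}\label{lem:decay}
Assume \eqref{eq:NS} and let $\lambda\in[0,\alpha]$. Let $q,r$ be non-negative, non-increasing, convex solutions of \eqref{eq:q}--\eqref{eq:r}, with $C_0$-Lipschitz derivatives and $q(0)=1$. Then $q(t)\le Ce^{-ct}$, with constants independent of $\lambda$, $q$ and $r$.
\end{lem}

By Lemma \ref{lem:conc}, $O_{N,K}(t)-q_N(t)^2\to0$. A Poisson variable of mean $\lambda N$, divided by $N$, tends to $\lambda$ in probability. The three lemmas therefore give
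\begin{equation}\label{eq:limit}
\limsup_{N\to\infty}\bar O_{N,\lambda}(t)\le Ce^{-ct}\qquad\text{for all }t\ge0,\ \lambda\le\alpha.
\end{equation}

\section{\label{sec:poly}Interpolation in the dimension: proof of Theorem \ref{thm:decor}}

Fix $\lambda\le\alpha$, let $K$ be Poisson of mean $\lambda N$, and write $\bar O_N=\bar O_{N,\lambda}$. Let $\nu_N$ be the spectral measure of $-L$ in $L^2(\pi_K)$ for the vector-valued function $x\otimes x$, averaged over $(K,F)$. It is a probability measure on $[0,\infty)$, and
\[
\bar O_N(t)=\int e^{-ts}\,d\nu_N(s).
\]

\begin{lem}\label{lem:moments}
For $j\ge1$, the moment $M_j(N)=\int s^jd\nu_N(s)$ is a polynomial in $1/N$ of degree at most $j$. With $\zeta=1/(d+1)$, it satisfies
\begin{equation}\label{eq:moments}
M_j(N)\le(C_1j^{2-\zeta})^j\qquad\text{for all }N\ge j.
\end{equation}
\end{lem}

\begin{proof}
We have $M_j(N)=\E\big[((-L)^jg)(x_0)\big]$ for $g(y)=(x_0\cdot y)^2$. Apply \eqref{eq:Lbound} $j$ times, with $n=2+2dj$ and $\varrho=j^{\zeta/2}$. Since $j^2/\varrho^2=j\varrho^{2d}=j^{2-\zeta}$, for $N\ge j$ we get
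\[
|(L^jg)(x_0)|\le\|L^jg\|_\varrho\le\varrho^2(C\Lambda j^{2-\zeta})^j.
\]
This proves \eqref{eq:moments}, because $\E\Lambda^j\le C^j$.

Now fix $x_0$. By \eqref{eq:ambient} and the product rule, $((NL)^jg)(x_0)$ is a sum of terms of the following form, and the list of terms does not depend on $N$. Start from a function
\[
g(y_0)H(y_1)\cdots H(y_l),\qquad l\le j,\quad y_0,\dots,y_l\in\R^{N+1}.
\]
Apply to it a product of operators $\nabla_{y_i}\cdot\nabla_{y_{i'}}$ and $y_i\cdot\nabla_{y_i}$, with Euclidean gradients. Then multiply by an integer times a power of $N-1$, and set all $y_i=x_0$.

By \eqref{eq:planted}, Wick's formula and the formula for the moments of a Poisson sum, the expectation of the displayed function is a polynomial in $N$ and in the inner products $y_i\cdot y_{i'}$ and $y_i\cdot x_0$. The operators above preserve this class of polynomials, as the dimension enters only through $\nabla_{y_i}\cdot y_i=N+1$. Setting all inner products equal to $1$, we find that $N^jM_j(N)$ is a polynomial in $N$. Its degree is at most $j$, since $M_j(N)$ stays bounded as $N\to\infty$.
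\end{proof}

It matters that the exponent in \eqref{eq:moments} is smaller than $2$. This is what allows the exponential to be replaced by a polynomial of low degree.

\begin{lem}\label{lem:approx}
Let $N$ be large and $t=(\log N)^2$. There are an integer $j\le(\log N)^C$ and a polynomial $p$ of degree at most $j$ such that
\[
|\bar O_n(t)-p(1/n)|\le N^{-2}\quad\text{for all integers }n\ge j,\qquad|p''|\le64j^8\quad\text{on }[0,1/(2j^2)].
\]
\end{lem}

\begin{proof}
We use classical inequalities of Bernstein, Chebyshev and Markov, see \cite{DL}. Let $j=\lceil(\log N)^{6/\zeta}\rceil$ and $R=8C_1j^{2-\zeta}$. The function $e^{-ts}$ is bounded by $e$ inside the Bernstein ellipse of $[0,R]$ with parameter $1+(tR)^{-1/2}$. So there is a polynomial $\chi$ of degree at most $j$ with
\[
\sup_{s\in[0,R]}|\chi(s)-e^{-ts}|\le C\sqrt{tR}\,e^{-j/(2\sqrt{tR})}\le e^{-c(\log N)^2}.
\]
As $|\chi|\le2$ on $[0,R]$, Chebyshev's growth bound gives $|\chi(s)|\le2(4s/R)^j$ for $s\ge R$. By \eqref{eq:moments}, for $n\ge j$,
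\[
\int_{s>R}|\chi(s)-e^{-ts}|\,d\nu_n(s)\le3(4/R)^jM_j(n)\le3\cdot2^{-j}.
\]
By Lemma \ref{lem:moments}, $\int\chi\,d\nu_n=p(1/n)$ for a polynomial $p$ of degree at most $j$. This proves the first claim.

For the second we argue as in \cite{CGTV}. Let $I=[0,1/(2j^2)]$. Markov's inequality gives $\sup_I|p'|\le4j^4\sup_I|p|$. Every point of $I$ is within $1/(8j^4)$ of a point $1/n\in I$, and $|p(1/n)|\le2$. Hence $\sup_I|p|\le2+\frac12\sup_I|p|$, so $\sup_I|p|\le4$. Two applications of Markov's inequality now bound $p''$.
\end{proof}

Let $N$, $t$, $j$ and $p$ be as in the lemma, and let $n=\lceil\sqrt N\rceil$. By \eqref{eq:limit}, $|p(0)|\le N^{-2}+Ce^{-ct}\le2N^{-2}$. By Taylor's formula, both $N(p(1/N)-p(0))$ and $n(p(1/n)-p(0))$ are within $32j^8/n$ of $p'(0)$. So for all $N\ge N_0$, where $N_0$ does not depend on $\lambda$,
\[
N\bar O_N(t)\le n\bar O_n(t)+N^{-1/3}.
\]
The function $\bar O_n$ is non-increasing. Thus $S(N):=N\bar O_N((\log N)^2)$ satisfies
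\[
S(N)\le S(\lceil\sqrt N\rceil)+N^{-1/3}\qquad\text{for }N\ge N_0.
\]
Iterate this inequality until the argument drops below $N_0$, where $S\le N_0$. The error terms have a bounded sum, so $S$ is bounded. Monotonicity in $t$ completes the proof of Theorem \ref{thm:decor}.\qed

\section{\label{sec:alg}One equation at a time: proof of Theorem \ref{thm:main}}

From now on, $\E$ refers to the original law of $F$ and to the randomness of the algorithm, while $\E_k^*$ refers to the planted law with $k$ equations. The description of the algorithm and Lemmas \ref{lem:weights} and \ref{lem:smooth} apply equally when the equations have different covariances.

The algorithm has parameters $\delta>0$ and $T,n,B\in\mathbb N$. Let $Q_k$ be the following Metropolis chain on $\SN$. From $x$, propose $y=(x+\delta g)/|x+\delta g|$, with $g$ a standard Gaussian vector, and accept with probability $\frac12\min\{1,e^{H_k(y)-H_k(x)}\}$. The proposal density depends only on $x\cdot y$. Hence $Q_k$ is reversible for $\pi_k$, and the factor $\frac12$ makes it positive semi-definite.

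A \emph{run} starts with a uniform point $x^{(0)}$ and weight $W_0=1$. For $k=0,\dots,K-1$ it does the following.
\begin{enumerate}
\item Draw $y_1,\dots,y_n$ independently, each by $T$ steps of $Q_k$ from $x^{(k)}$.
\item Set $\omega_k=\frac1n\sum_iw(f^{(k+1)}(y_i))$ and $W_{k+1}=W_k\omega_k$.
\item Choose $x^{(k+1)}$ among the $y_i$, with probabilities proportional to $w(f^{(k+1)}(y_i))$.
\end{enumerate}
The run is then accepted with probability $\min\{1,W_K/B\}$. The algorithm makes $NB$ independent runs and outputs the point $x^{(K)}$ of the first accepted one, or an arbitrary point if there is none.

Let $\cF_k$ be generated by $f^{(1)},\dots,f^{(k)}$ and the first $k$ rounds of a run. Define $\Gamma_k$ by $\Gamma_k(x\cdot y)=\E\,w(f^{(k+1)}(x))w(f^{(k+1)}(y))$, and set
\[
v_k=\frac{\Gamma_k(1)}n+\E\big[\Gamma_k(y_1\cdot y_2)-1\,\big|\,\cF_k\big].
\]
This is a function of the first $k$ equations and $x^{(k)}$.

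\begin{lem}\label{lem:weights}
For every measurable $\psi\ge0$ on $\SN$,
\begin{equation}\label{eq:unbiased}
\E\big[W_k\psi(x^{(k)})\,\big|\,F\big]=\int\psi(x)\prod_{i\le k}w(f^{(i)}(x))\,dx.
\end{equation}
Moreover, $\E[\omega_k|\cF_k]=1$, $\E[\omega_k^2|\cF_k]\le1+v_k$, and
\begin{equation}\label{eq:entropy}
\E\,W_K\log W_K\le\sum_{k<K}\E_k^*v_k.
\end{equation}
\end{lem}

\begin{proof}
Given $F$ and the first $k$ rounds, the mean of $\omega_k\psi(x^{(k+1)})$ is $Q_k^T\big(w(f^{(k+1)})\psi\big)(x^{(k)})$, where $Q_k^T$ is the $T$-th power of $Q_k$. Since $Q_k$ preserves $\pi_k$, \eqref{eq:unbiased} follows by induction. In particular, weighting by $W_k$ gives the first $k$ equations and $x^{(k)}$ the law $\P_k^*$.

The polynomial $f^{(k+1)}$ is independent of $\cF_k$ and of $y_1,\dots,y_n$. Averaging over it first gives the two conditional moments of $\omega_k$. Thus $W_k$ is a martingale. Using $s\log s\le s^2-s$,
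\[
\E\,W_K\log\omega_k=\E\,W_k\omega_k\log\omega_k\le\E\,W_kv_k=\E_k^*v_k.
\]
Summing over $k$ gives \eqref{eq:entropy}.
\end{proof}

Let $Z=\E[W_K|F]$ and $e_F=\E[W_K\indic\{W_K>B\}|F]$. Given $F$, an accepted point has the law of $x^{(K)}$ weighted by $\min\{W_K,B\}$, and each run is accepted with probability at least $(Z-e_F)/B$. By \eqref{eq:unbiased},
\begin{equation}\label{eq:reject}
\TV\big({\rm Law}(x^{\rm alg}\,|\,F),\pi_K\big)\le\frac{e_F}Z+e^{-N(Z-e_F)}.
\end{equation}
We therefore need an upper bound on \eqref{eq:entropy} and a lower bound on $Z$. The next lemma connects the Metropolis chain to the diffusion. Here and below, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\P_k^*)$.

\begin{lem}\label{lem:smooth}
Suppose that $\delta N(1+\sup|\nabla H_k|)\le\frac1{10}$ with $\P_k^*$-probability at least $1-e^{-N}$. Let $\phi(x)=x^{\otimes l}$ for some $l\ge1$, and let $u=Q_k^T\phi$. Then
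\[
\E_k^*(y_1\cdot y_2)^l=\|u\|^2\le\langle\phi,u\rangle,
\]
and there is a function $\bar u$, smooth in $x$, with
\[
\|u-\bar u\|+\|\nabla\bar u\|\le\varepsilon_0:=C\delta^{-1}\big(T^{-1/2}+e^{-cN}\big).
\]
\end{lem}

\begin{proof}
The equality holds because $y_1$ and $y_2$ are conditionally independent. The spectrum of $Q_k$ lies in $[0,1]$, which gives $\|u\|^2\le\langle\phi,u\rangle$ and $\langle u,(1-Q_k)u\rangle\le1/(2T)$.

Let $y$ be the proposal from $x$. On the assumed event, if $|g|\le N$, it is accepted with probability at least $1/4$. Since $|u|\le1$, the bound on the Dirichlet form yields
\[
\E_k^*|u(y)-u(x)|^2\le4/T+Ce^{-cN}.
\]
Let $\bar u(x)=\E_gu(y)$, where $\E_g$ averages over $g$. This is a Gaussian convolution, so it is smooth, and $\nabla_0\bar u(x)=\delta^{-1}\E_g[g\otimes(u(y)-u(x))]$. By Jensen's and Bessel's inequalities, both $|u(x)-\bar u(x)|^2$ and $\delta^2|\nabla\bar u(x)|^2$ are at most $\E_g|u(y)-u(x)|^2$.
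\end{proof}

We now choose $\delta=N^{-3}$, $T=N^8$ and $n=B=N$, for a total of $O(N^{12})$ evaluations. By \eqref{eq:Lambda} and \eqref{eq:bounds}, Lemma \ref{lem:smooth} applies for large $N$, with $\varepsilon_0\le C/N$.

Take $l=2$ and $t=(\log N)^2$. For each $F$, write $\phi=\phi_0+\phi_1$, where $\phi_0$ is the spectral projection of $\phi$ for $-L$ on $[0,1/t]$. Then $\|\phi_0\|^2\le e\,O_{N,k}(t)$, and
\[
|\langle\phi_1,\bar u\rangle|\le\sqrt{t\,\langle\bar u,-L\bar u\rangle}=\sqrt{t/N}\,\|\nabla\bar u\|.
\]
Therefore $\|u\|^2\le\langle\phi,u\rangle\le\|\phi_0\|\|u\|+3\varepsilon_0$, and so
\[
\E_k^*(y_1\cdot y_2)^2\le e\,O_{N,k}(t)+C/N.
\]
Expanding $w$ in Hermite polynomials shows that $\Gamma_k(q)$ is a power series in $\xi(q)$ with non-negative coefficients and constant term $1$. Hence $\Gamma_k(q)-1\le\Gamma_k(1)|\xi(q)|\le Cq^2$, and $\E_k^*v_k\le C(O_{N,k}(t)+1/N)$.

For $k<K$ we have $\int_0^Ke^{-s}s^k/k!\,ds\ge\frac12$, since the median of a Gamma variable is below its mean. Thus \eqref{eq:entropy} and Theorem \ref{thm:decor} give
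\begin{equation}\label{eq:entropy2}
\E\,W_K\log W_K\le C+C\int_0^K\bar O_{N,s/N}(t)\,ds\le C.
\end{equation}
In particular, $\E e_F\le C/\log N$. For the lower bound on $Z$ we adapt an argument of Talagrand \cite[Section 2.2]{Talagrand}.

\begin{lem}\label{lem:Z}
For large $N$, all $K\le\alpha N$ and all $s\in(0,1)$, we have $\P(Z<s)\le Cs^c$.
\end{lem}

\begin{proof}
Let $m_k=\iint(x\cdot y)^2\,d\pi_k\,d\pi_k$. The planted laws are consistent in $k$, and $m_k$ is the squared norm of the conditional mean of $x\otimes x$ given the first $k$ equations. So $\E_k^*m_k$ is non-decreasing in $k$. By the spectral theorem it is at most $O_{N,k}(t)$. A Poisson variable of mean $K$ is at least $K$ with probability at least $\frac12$, whence
\[
\E_K^*m_K\le2\bar O_{N,K/N}(t)\le C/N.
\]
View $Z$ as a function of the standard Gaussian vector $G$ of all tensor entries. By \eqref{eq:bounds},
\[
|\nabla_G\log Z|^2=\iint h(x)\cdot h(y)\,\xi(x\cdot y)\,d\pi_K\,d\pi_K\le CN\Lambda m_K.
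\]
Under $\P_K^*$, the system has density $Z$ with respect to $\P$. Hence $\P_K^*(Z<\frac18)\le\frac18$. By \eqref{eq:entropy2} and Jensen's inequality, $\E_K^*\log_+Z\le C$. So for a large constant $C_2$, the set
\[
\mathcal A=\big\{\tfrac18\le Z\le C_2,\ |\nabla_G\log Z|\le C_2\big\}
\]
has planted probability at least $\frac12$, and therefore $\P(\mathcal A)\ge1/(2C_2)$.

The systems $F,F'$ with tensors $G,G'$ satisfy $|F(x)-F'(x)|\le|G-G'|$ on $\SN$. Jensen's inequality for the Gibbs measure of $F'$ gives
\[
\log Z(G)\ge\log Z(G')+\nabla_G\log Z(G')\cdot(G-G')-\frac a2|G-G'|^2.
\]
It follows that $\log Z(G)\ge-C(1+{\rm dist}(G,\mathcal A)^2)$. We conclude by the Gaussian concentration inequality $\P({\rm dist}(G,\mathcal A)>\varrho)\le e^{-\varrho^2/4}/\P(\mathcal A)$.
\end{proof}

Outside an event of probability at most $C(\log N)^{-c}$, we now have $Z\ge(\log N)^{-1/4}$ and $e_F\le(\log N)^{-1/2}$. By \eqref{eq:reject}, the expected total variation error is at most $C(\log N)^{-c}$. This proves Theorem \ref{thm:main}.\qed

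\subsection{Proof of Corollary \ref{cor:spin}}

Take $a=0$, $b=\beta$ and $K=N+1$. The function $\beta^2(1-q)\xi'(q)/q$ extends continuously to $[0,1]$, where it is smaller than $1$. So \eqref{eq:NS} holds for some $\alpha>1$. Given $f$, draw independent copies $g^{(1)},\dots,g^{(K)}$ of \eqref{eq:f}, and set
\[
f^{(k)}=\frac f{\sqrt K}+g^{(k)}-\frac1K\sum_{i=1}^Kg^{(i)}.
\]
A computation of covariances shows that the $f^{(k)}$ are independent copies of \eqref{eq:f}. Moreover $H_K=\beta\sqrt K\,f$. Apply Theorem \ref{thm:main} and average over the $g^{(i)}$.\qed

\section{\label{sec:zeros}Exact zeros: proof of Theorem \ref{thm:zeros}}

We may assume $\epsilon<1/3$. Take $b=0$ and $a=\tau^{-2}$, where $\tau=N^{-A'}$ and $A'$ is a constant, large in terms of $A$. The bound \eqref{eq:Lambda} holds uniformly in $\tau$ and in the degrees. Hence $\sup|\nabla H_k|\le CN\tau^{-2}$ with planted probability at least $1-e^{-N}$, and Lemma \ref{lem:smooth} applies with $\delta=\tau^2N^{-3}$. Theorem \ref{thm:decor} is not uniform in $\tau$, so we replace it by a direct estimate.

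\begin{lem}\label{lem:tangent}
Fix an integer $j\ge1$, and let $T$ be a sufficiently large power of $N$. For $k\le K$ and $m=N-k$,
\[
\E_k^*(y_1\cdot y_2)^{2j}\le C_j(N/m^2)^j.
\]
\end{lem}

\begin{proof}
Let $\mathbf M(x)$ be the $k\times N$ matrix with rows $d_i^{-1/2}\nabla f^{(i)}(x)$. Let $\mathbf M^+$ be its pseudo-inverse, and $\Pi$ the orthogonal projection of the tangent space onto its kernel. Put $\mathcal Lg={\rm div}(\Pi\nabla g)$ and $\eta={\rm div}\,\Pi$.

Under $\P_k^*$, the matrix $\mathbf M(x)$ is standard Gaussian. It is independent of the normalized spherical Hessians
\[
\mathbf S_i=d_i^{-1/2}\nabla^2f^{(i)}(x)=\sqrt{d_i-1}\,\mathbf W_i-\sqrt{d_i}\,f^{(i)}(x)\,\mathbf I.
\]
Here the $\mathbf W_i$ are GOE matrices with off-diagonal variance $1$, the $f^{(i)}(x)$ are centered Gaussian variables of variance at most $\tau^2$, and all of these are independent. Differentiating $\Pi=\mathbf I-\mathbf M^+\mathbf M$ gives
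\[
\eta=-\sum_{i\le k}\big({\rm tr}(\Pi\mathbf S_i)\,\mathbf I+\Pi\mathbf S_i\big)\mathbf M^+e_i.
\]
So, given $\mathbf M$, the vector $\eta$ is centered Gaussian with mean square norm at most $Cm\sum_i|\mathbf M^+e_i|^2$. Each $|\mathbf M^+e_i|^{-2}$ is the squared distance from one row of $\mathbf M$ to the span of the others, a $\chi^2$ variable with $m+1$ degrees of freedom. Therefore $\E_k^*|\eta|^{2j}\le C_jN^j$.

For $z\in\SN$ let $g_z(x)=(z\cdot x)^{2j}$. Since $\mathcal L(z\cdot x)=-m\,z\cdot x+z\cdot\eta$, Young's inequality gives
\begin{align*}
\mathcal Lg_z&\le-2jm\,g_z+2j|z\cdot x|^{2j-1}|\eta|+4j^2|z\cdot x|^{2j-2}\\
&\le-m\,g_z+C_jm\big((|\eta|/m)^{2j}+m^{-j}\big).
\end{align*}
Let $\phi$, $u$ and $\bar u$ be as in Lemma \ref{lem:smooth}, with $l=2j$. Averaging over $z\sim Q_k^T(x,\cdot)$ and over $\P_k^*$, we get
\[
\langle u,\mathcal L\phi\rangle\le-m\langle u,\phi\rangle+C_jm(N/m^2)^j.
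\]

Almost surely, $\Pi$ is smooth outside an algebraic set of codimension at least two and has integrable derivatives, so we may integrate by parts. Since $\Pi\nabla H_k=0$, this gives $\langle\bar u,\mathcal L\phi\rangle=-\langle\nabla\bar u,\Pi\nabla\phi\rangle$. Both $\|\nabla\phi\|$ and $\|\mathcal L\phi\|$ are at most $C_jN$. Hence $|\langle u,\mathcal L\phi\rangle|\le C_jN\varepsilon_0$, which is at most $N^{-j}$ for a suitable $T$. The claim follows from $\|u\|^2\le\langle u,\phi\rangle$.
\end{proof}

We first bound the weights. Here $\Gamma_k(q)=(1-\theta^2q^{2d_{k+1}})^{-1/2}$. This is at most $2/\tau$ everywhere, and at most $1+q^4$ for $|q|\le\frac12$. Take $j$ large in Lemma \ref{lem:tangent}. Then $|y_1\cdot y_2|$ exceeds $N^{(1+\epsilon)/2}/(N-k)$ with planted probability at most $\tau N^{-12}$. Choose $n=\lceil N^2/\tau\rceil$. By Markov's inequality, outside an event of $\P_k^*$-probability at most $N^{-10}$,
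\begin{equation}\label{eq:vk}
v_k\le\bar v_k:=4N^{-2}+N^{2+2\epsilon}(N-k)^{-4}.
\end{equation}
The assumption on $K$ gives $\sum_{k<K}\bar v_k\to0$. Let $\mathcal G$ be the event that \eqref{eq:vk} holds in every round of a run. By Lemma \ref{lem:weights},
\[
\E\,W_K\indic_{\mathcal G^c}\le N^{-9},\qquad\E\,W_K^2\indic_{\mathcal G}\le\prod_{k<K}(1+\bar v_k)\le2.
\]
Thus $\E\,W_K\indic\{W_K>N^9\}\le3N^{-9}$.

To obtain the Hausdorff measure we include a Jacobian in the weight. Let $\hat J(x)$ be $\det(\nabla F\,\nabla F^\top)^{1/2}(x)$ divided by its mean. The gradients at a point are independent of the values there. So under both $\P$ and $\P_K^*$, $\hat J(x)$ is a normalized product of independent $\chi_i$ variables, $N-K<i\le N$. As $(\E\chi_i)^2\ge i-1$, its second moment is at most $N$.

In the acceptance step, replace $W_K$ by $W'=W_K\hat J(x^{(K)})$ and take $B=N^{12}$. By the Cauchy--Schwarz inequality,
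\begin{equation}\label{eq:Wprime}
\E\,W'\indic\{W'>B\}\le\big(N\,(3N^{-9}+N^{-5})\big)^{1/2}\to0.
\end{equation}
The unnormalized target is now $\rho(dx)=\hat J(x)\prod_kw(f^{(k)}(x))\,dx$, whose expected mass is $1$.

It remains to compare $\rho$ with $\sigma_V$. Let $\mathcal H_s$ be the $(N-K)$-dimensional Hausdorff measure on $\{F=s\}\cap\SN$, and let $\sol=\mathcal H_0(V)$. The co-area formula and the Kac--Rice formula for $\E\sol$ give
\begin{equation}\label{eq:coarea}
\rho=\frac{(1+\tau^2)^{K/2}}{\E\sol}\int_{\R^K}\mathcal H_s\;\mathsf N(0,\tau^2\mathbf I)(ds).
\end{equation}
Call $x$ \emph{good} if $\Lambda\le N$, $|F(x)|\le N\tau$, and the least singular value of $\nabla F(x)$ is at least $1/N$. The last condition fails with planted probability at most $N^{-2}\sum_i\E|\mathbf M^+e_i|^2\le CN^{-5/3}$, and the first two with exponentially small probability. By the Cauchy--Schwarz inequality, the expected $\rho$-mass of the points that are not good tends to zero.

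For a good point $x$ with $F(x)=s$, let $\Phi(x)$ be the result of following the vector field $X_s(y)=-(\nabla F(y))^+s$ for unit time from $x$. At other points set $\Phi(x)=x$. For large $A'$, the least singular value stays above $1/(2N)$ along this path, so that $|X_s|\le2N^2\tau$ and $\|\nabla X_s\|_{\rm op}\le CN^4\tau$. Thus $\Phi(x)\in V$ and $|\Phi(x)-x|\le N^{-A}$. On the good part of each level set, $\Phi$ is injective and changes volumes by a factor $1+O(N^5\tau)$. By \eqref{eq:coarea},
\[
\Phi_*(\rho|_{\rm good})\le(1+o(1))\,\mathcal H_0/\E\sol.
\]
Both sides have expected mass $1+o(1)$. So the expected total variation norm of $\Phi_*\rho-\mathcal H_0/\E\sol$ tends to zero.

By \cite[Theorem 2]{Subag}, ${\rm Var}(\sol/\E\sol)\to0$ uniformly over homogeneous systems. Hence $\rho(\SN)\to1$ in probability. Using \eqref{eq:Wprime} as in \eqref{eq:reject}, the conditional law of $x^{\rm alg}$ is within expected total variation distance $o(1)$ of $\rho/\rho(\SN)$. The theorem follows with $x^*=\Phi(x^{\rm alg})$.\qed

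\section*{Appendix: proof of Lemma \ref{lem:decay}}

Let $s_0<1$ be the left-hand side of \eqref{eq:NS}, and let $q_\infty$ and $r_\infty$ be the limits of $q$ and $r$ at infinity. By convexity, $q'(t)\to0$. Dominated convergence in \eqref{eq:q} and \eqref{eq:r}, together with $r(0)=\lambda(\mu^2+a\theta)$ and $a(1-\theta)=\theta$, gives
\[
q_\infty=r_\infty\,\xi'(q_\infty)(1-q_\infty),\qquad r_\infty=\lambda\Big(\mu^2+\frac{\theta^2\xi(q_\infty)}{1-\theta\xi(q_\infty)}\Big).
\]
The first equation excludes $q_\infty=1$, and \eqref{eq:NS} excludes $q_\infty\in(0,1)$. So $q_\infty=0$ and $r_\infty=\lambda\mu^2$.

The polynomial $\Xi(q)=\xi'(q)/q$ has non-negative coefficients. Hence $r(t)\Xi(q(t))$ decreases to $\lambda\mu^2\xi''(0)\le s_0$. The triples $(\lambda,q,r)$ in the lemma form a compact set for $C^1$ convergence on bounded intervals. So there is a single $t_0$ such that, for all of them,
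\[
M(t):=r(t)\xi'(q(t))\le s_1q(t)\quad\text{for }t\ge t_0,\qquad s_1:=\frac{1+s_0}2.
\]
Choose a constant $C_3$ with $1+\int_0^{t_0}e^tM(t)\,dt\le C_3$ for all these triples.

The function $g=-q'$ is a probability density on $[0,\infty)$, and \eqref{eq:q} reads
\[
q=g+M*g.
\]
Integrating against $e^{-zt}$ gives $\int e^{-zt}q\le C_3+s_1\int e^{-zt}q$. Letting $z\downarrow0$, we get $\int q\le C_3/(1-s_1)$.

For $\gamma\in(0,1)$ and $y\ge1$, let $\psi(t)=\min\{e^{\gamma t},y\}$ and $I(y)=\int\psi q$. The function $I$ is finite and continuous. We have $\psi(s+t)\le\psi(s)\psi(t)$, and integration by parts gives $\int\psi g\le1+\gamma I(y)$. Therefore
\[
I(y)\le\big(1+\gamma I(y)\big)\big(C_3+s_1I(y)\big).
\]
Let $I_*=2C_3/(1-s_1)$, so that $C_3+s_1I_*<I_*$. If $\gamma$ is small enough in terms of $C_3$ and $s_1$, the last display rules out the value $I(y)=I_*$. Since $I(1)<I_*$, continuity gives $I(y)<I_*$ for all $y$. Thus $\int_0^\infty e^{\gamma t}q(t)\,dt\le I_*$. As $q$ is non-increasing, $q(t)\le Ce^{-\gamma t}$.\qed

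\end{document}
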